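# Quantum Sparsifiers and Random Spanning Trees of Unweighted Graphs in Õ(n) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take a graph with $n$ nodes and $m$ edges, stored as adjacency lists. A quantum computer can compute a spectral sparsifier of it, or sample a random spanning tree, in $\widetilde O(\sqrt{mn})$ time, and both bounds are tight. The lower bounds, however, hide information in edge weights. Do they survive when the graph is unweighted?

We show that they do not. For any simple unweighted graph, we compute an $\varepsilon$-spectral sparsifier in $\widetilde O(n\varepsilon^{-2})$ quantum time and sample a uniform spanning tree in $\widetilde O(n)$ quantum time. The first result answers a question of Apers and de Wolf, and the second confirms a conjecture of Apers, Gao, Ji, and Liu. If the weights lie in $[1,W]$, both running times grow by a factor of $\sqrt W$. We prove that this is optimal up to logarithmic factors.

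Our approach comes from the adjacency oracles of Bodwin and Fleischmann, which recognize the important edges of a graph without having to find them. We build such an oracle for spectral importance, and we prove that the edges missed by degree-based sampling carry so little total importance that Grover search can sample them in $\widetilde O(n)$ time. The same structure gives a classical adjacency oracle for spectral sparsifiers with $\widetilde O(n)$ preprocessing time.

## 1 Introduction

Many algorithms for cuts, flows, and linear systems begin by solving the following problem.

> **Spectral Sparsification**
> - **Input:** An undirected graph $G$ with $n$ nodes, $m$ edges, and Laplacian $L$, and a parameter $0<\varepsilon\le 1/2$.
> - **Output:** A reweighted subgraph $H$ with $O(\varepsilon^{-2}n\log n)$ edges such that $(1-\varepsilon)L\preceq L_H\preceq(1+\varepsilon)L$.

Classically this takes $\widetilde O(m)$ time [SS11]. One cannot do much better, because a single bridge can be hidden among the edges of two dense clusters. Apers and de Wolf [AdW22] gave a quantum algorithm running in $\widetilde O(\sqrt{mn}/\varepsilon)$ time, along with a matching lower bound. Their bound is the cost of finding $n/\varepsilon^2$ important edges among $m$ unimportant ones by Grover search.

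With weights, it is easy to make an edge unimportant. Without weights, the natural way is to bury the edge in a dense cluster, and clusters use up nodes: a simple $d$-regular graph has room for only $n/d$ of them. Dürr, Heiligman, Høyer, and Mhalla [DHHM06] showed that *some* spanning tree can indeed be found in $\widetilde O(n)$ quantum time. We show that the same time suffices to approximate the entire Laplacian.

### 1.1 Quantum Algorithms for Spectral Sparsifiers

**Open Question (cf. [AdW22]).** Can the $\widetilde O(\sqrt{mn}/\varepsilon)$ running time be improved for unweighted graphs?

We determine the complexity for unweighted graphs, and more generally for graphs with bounded weights.

**Theorem 1.1 (Spectral Sparsifiers).** *Consider graphs with edge weights in $[1,W]$, where $1\le W\le n$.*

- ***(Upper Bound)*** *A quantum algorithm solves Spectral Sparsification with high probability in $\widetilde O(n\sqrt W\varepsilon^{-2})$ time. For unweighted graphs this is $\widetilde O(n\varepsilon^{-2})$.*
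- ***(Lower Bound)*** *There is a constant $\varepsilon_0>0$ such that, if $\varepsilon\le\varepsilon_0$ and $W\varepsilon^{-2}\le n$, every quantum algorithm that succeeds with probability $2/3$ makes $\Omega(n\sqrt W\varepsilon^{-2})$ queries.*

For dense unweighted graphs and constant $\varepsilon$, the time drops from $\widetilde O(n^{3/2})$ to $\widetilde O(n)$. At $W=\varepsilon^2n$, our bound meets the $n^{3/2}/\varepsilon$ bound of [AdW22].

We use the model of [AdW22]. Graphs have no loops or parallel edges. An algorithm may query, in superposition, the number $d_v$ of neighbors of a node $v$, its $i$-th neighbor, and the weight of that edge. Time counts gates, queries, and operations on a classical-write, quantum-read memory (QRAM).

The notation $\widetilde O$ hides $\operatorname{polylog}(n)$ factors, and "high probability" means $1-n^{-c}$ for any desired constant $c$. We assume $\varepsilon\ge1/n$, since otherwise we can read the whole graph. All numbers are polynomially bounded, and we suppress the $n^{-c}$ errors from rounding them and from drawing Poisson variables.

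Running classical algorithms [Kar00, ST14] on the sparsifier, as in [AdW22], gives the following.

**Corollary 1.2.** *On unweighted graphs, each of the following can be computed with high probability in $\widetilde O(n\varepsilon^{-2})$ quantum time: a $(1+\varepsilon)$-approximate minimum cut; a $(1+\varepsilon)$-approximation of a given effective resistance; and, given a vector $a$, an explicit vector $z$ with $\|z-L^+a\|_L\le\varepsilon\|L^+a\|_L$.*

Apers and Lee [AL21] asked whether the minimum cut of an unweighted graph can be approximated with fewer than $\sqrt{mn}$ queries. Some approximation is necessary here, as the exact value requires $\Omega(n^{3/2})$ queries on dense simple graphs [LRL26, Sen26]. We do not claim that the dependence on $\varepsilon$ in Corollary 1.2 is optimal.

### 1.2 Quantum Algorithms for Random Spanning Trees

For a connected graph $G$, let $\mu_G$ be the distribution that picks a spanning tree with probability proportional to the product of its edge weights. One can sample from $\mu_G$ classically in $\widetilde O(m)$ time [ALOVV21]. Apers, Gao, Ji, and Liu [AGJL25] gave an $\widetilde O(\sqrt{mn})$-time quantum algorithm and proved it optimal for weighted graphs. Later work on quantum tree sampling [HTS26] also relies on the sparsifier of [AdW22].

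**Open Question (cf. [AGJL25]).** Can the running time be improved for unweighted graphs, perhaps to $\widetilde O(n)$?

The authors of [AGJL25] conjectured that an improvement exists. We obtain the bound they suggested.

**Theorem 1.3 (Random Spanning Trees).** *Consider connected graphs with edge weights in $[1,W]$, where $1\le W\le n$.*

- ***(Upper Bound)*** *For any constant $c$, a quantum algorithm samples from $\mu_G$, within total variation distance $n^{-c}$, in $\widetilde O(n\sqrt W)$ time.*
- ***(Lower Bound)*** *If $W\le n/4$, sampling within total variation distance $1/8$ requires $\Omega(n\sqrt W/\log n)$ time.*

### 1.3 Quantum Search vs. Adjacency Oracles

Bodwin and Fleischmann [BF23] get around the hidden bridge by changing the output. In $\widetilde O(n)$ classical time they build an *adjacency oracle*, a data structure that tells in $\widetilde O(1)$ time whether a given edge belongs to a fixed sparse spanning subgraph. Random sampling reveals the bulk of the graph, and an edge that sampling missed is recognized when a user asks about it. Their analysis assigns each edge to the bucket of its smaller side. It then balances two counts: there are at most $n/2^b$ components of size about $2^b$, and they contain $O(n2^b)$ edges.

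We let Grover search play the part of the user, and we prove a spectral form of this balance. Assign each edge to the bucket $b$ for which its smaller endpoint degree is about $2^b$. In an unweighted graph, the edges of bucket $b$ are of two kinds.

- *Light* edges have effective resistance $O(2^{-b})$. Sampling by degree handles them.
- *Heavy* edges have larger resistance. We show that their resistances sum to $O(n/2^b)$.

So a sparsifier needs only $\widetilde O(n/2^b)$ heavy edges from among $O(n2^b)$ candidates. Given an oracle that recognizes them, the search costs $\widetilde O(\sqrt{n2^b\cdot n/2^b})=\widetilde O(n)$ in every bucket.

Several other ingredients are borrowed. Combining a resistance data structure [SS11] with Grover search is due to [AdW22]. Building that structure through a sequence of regularized Laplacians follows [LMP13, KLMMS17]. Our Markov chain on trees is a Poisson version of the large-step walk of [AD20, ALV22], which [AGJL25] also uses. The main new ingredients are the bound on heavy edges in Section 2 and the sampler that exploits it in Section 3.

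### 1.4 Adjacency Oracles for Spectral Sparsifiers

If we drop the quantum search, we can still represent a sparsifier implicitly.

**Theorem 1.4 (Adjacency Oracles for Spectral Sparsifiers).** *Given an unweighted graph $G$ and $\varepsilon$, a classical randomized algorithm builds the following data structure in $\widetilde O(n)$ time. Queried with an edge of $G$, it deterministically returns a weight (possibly zero) in $\widetilde O(1)$ time. With high probability, these weights form a solution to Spectral Sparsification.*

The preprocessing time does not depend on $\varepsilon$. This extends the connectivity oracles of [BF23] to the full spectrum. For comparison, Lee [Lee14] computes explicit sparsifiers in sublinear time, at the price of an additive error.

## 2 Edges of High Leverage

Let $G=(V,E,w)$. For a pair $e=\{u,v\}$, write $\chi_e=\mathbf 1_u-\mathbf 1_v$. For nonnegative edge weights $x$, let $L_x=\sum_e x_e\chi_e\chi_e^\top$, so that $L=L_w$. For a positive semidefinite matrix $K$, let
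$$R_e(K)=\chi_e^\top K^+\chi_e .$$
The *leverage* of an edge is $\tau_e=w_eR_e(L)\le1$. Taking a trace shows that $\sum_e x_eR_e(K)\le n$ whenever $K\succeq L_x$. In particular, $\sum_e\tau_e\le n$.

A node $v$ is in *bucket* $b$ if $2^b\le d_v<2^{b+1}$. There are $B=\lfloor\log_2n\rfloor+1$ buckets. Each edge is *owned* by its endpoint of smaller degree, with ties broken by name. Let $E_b$ be the set of edges whose owner is in bucket $b$.

### 2.1 Regular Graphs

For intuition, suppose that $G$ is unweighted and $d$-regular, with adjacency matrix $A$. Since $\operatorname{tr}A^2=nd$, at most $4n/d$ eigenvalues of $A$ exceed $d/2$. Outside these few directions we have $L\succeq (d/2)I$, so the other directions add at most $4/d$ to the resistance of any edge. Each exceptional direction adds at most $1$ to the sum of all edge resistances. Hence the resistance in excess of $4/d$ totals at most $4n/d$.

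### 2.2 Extending to General Graphs

In general, nodes of high degree may be joined mostly through nodes of low degree, and the argument above does not apply. We rescale the columns of the random walk matrix to handle this.

**Lemma 2.1.** *Let $x\in[0,1]^E$ and $d>0$. Let $U$ be a set of nodes $v$ that each satisfy $\sum_u x_{uv}\ge d$. There is a subspace $Y\subseteq\mathbb R^V$ of codimension at most $4n/d$ such that*
$$y^\top L_xy\ \ge\ \frac{3d}{8}\sum_{v\in U}y_v^2\qquad\text{for all }y\in Y.$$

*Proof.* For $v\in U$ and $u\in V$, let $P_{vu}=x_{uv}/\sum_{u'}x_{u'v}$. The rows of $P$ sum to $1$. Since there are no parallel edges, its entries are at most $1/d$. Let $c_u=\sum_{v\in U}P_{vu}$, and let $Q_{vu}=P_{vu}/\sqrt{c_u}$, with $Q_{vu}=0$ if $c_u=0$. Each column of $Q$ has squared norm at most $1/d$, so $\|Q\|_F^2\le n/d$. Thus $Q$ has at most $4n/d$ singular values above $1/2$.

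Let $Y$ consist of the vectors $y$ whose restriction $y_U$ is orthogonal to the corresponding left singular vectors. For $y\in Y$ we have $\|Q^\top y_U\|\le\|y_U\|/2$. Setting $z_u=\sqrt{c_u}\,y_u$, we get
$$\sum_{v\in U}\sum_uP_{vu}(y_v-y_u)^2=\|y_U\|^2-2y_U^\top Qz+\|z\|^2\ \ge\ \|y_U\|^2-\|Q^\top y_U\|^2\ \ge\ \tfrac34\|y_U\|^2 .$$
Finally, $P_{vu}\le x_{uv}/d$ and each edge appears at most twice on the left, so the left side is at most $(2/d)\,y^\top L_xy$. ∎

We next convert this into a bound on resistances. The set $X$ below is needed only in Section 6.

**Lemma 2.2.** *Let $x,d,U$ be as in Lemma 2.1, let $X\subseteq V$, and let $K=L_x+\gamma I$ with $\gamma>0$. Then*
$$\sum_{e\in E:\ e\subseteq U\cup X}x_e\max\{R_e(K)-6/d,\ 0\}\ \le\ 4n/d+|X|.$$

*Proof.* Let $Y'$ consist of the vectors in $Y$ that vanish on $X$. Its codimension $r$ is at most $4n/d+|X|$. For $y\in Y'$ and $e\subseteq U\cup X$, Lemma 2.1 gives
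$$(\chi_e^\top y)^2\le2\|y_U\|^2\le(6/d)\,y^\top Ky .$$

Choose a basis $f_1,\dots,f_n$ that is orthonormal for the inner product defined by $K$, such that $f_{r+1},\dots,f_n$ span $Y'$. Then $K^{-1}=\sum_jf_jf_j^\top$, so $R_e(K)=\sum_j(\chi_e^\top f_j)^2$. The terms with $j>r$ sum to
$$\max\{(\chi_e^\top y)^2:\ y\in Y',\ y^\top Ky=1\}\le 6/d .$$
The sum in the lemma is therefore at most
$$\sum_{e}x_e\sum_{j\le r}(\chi_e^\top f_j)^2=\sum_{j\le r}f_j^\top L_xf_j\le r. \qquad ∎$$

**Corollary 2.3.** *If the weights of $G$ lie in $[1,W]$, then for every bucket $b$,*
$$\sum_{e\in E_b:\ \tau_e>12W/2^b}\tau_e\ \le\ \frac{8nW}{2^b}.$$

*Proof.* Apply Lemma 2.2 with $x=w/W$, $d=2^b/W$, $U=\{v:d_v\ge2^b\}$, and $X=\emptyset$. Every edge of $E_b$ lies inside $U$. As $\gamma\to0$, the quantity $x_eR_e(K)$ tends to $\tau_e$. If $\tau_e>12/d$, then the term for $e$ tends to at least $\tau_e-6/d\ge\tau_e/2$. ∎

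## 3 Quantum Sparsifiers

We will use three known tools.

**Fact 3.1 (Resistance sketches [SS11]).** *Given an explicit $h$-edge weighted graph $H$ and $\gamma>0$, let $M=L_H+\gamma I$. In $\widetilde O(n+h)$ classical time one can build a data structure that deterministically returns a value $\rho_e$ for any pair $e$ in $\widetilde O(1)$ time. With high probability, $R_e(M)\le\rho_e\le2R_e(M)$ for all pairs.*

Here $R_e(M)$ is an ordinary effective resistance once we join a new node to every node by an edge of weight $\gamma$.

**Fact 3.2 (Matrix Bernstein [Tro12]).** *Let $K\succeq L_x$, and let $N_e\sim\operatorname{Poi}(\lambda_e)$ be independent, with $\lambda_e>0$ and $\lambda_e\ge s\,x_eR_e(K)$. Put $\hat x_e=x_eN_e/\lambda_e$. For $0<\varepsilon\le1$, we have $-\varepsilon K\preceq L_{\hat x}-L_x\preceq\varepsilon K$ except with probability $2ne^{-\varepsilon^2s/3}$.*

To obtain this form, write each Poisson variable as a limit of sums of Bernoulli variables. After normalizing by $K$, each summand has norm at most $1/s$, and the total variance is at most $1/s$.

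**Fact 3.3 (Quantum search [AdW22]).** *All $k$ marked items among $J\ge1$ items can be listed with high probability in $\widetilde O(\sqrt{J(k+1)})$ time, if testing an item takes $\widetilde O(1)$ time. Also, a time-$q$ quantum algorithm with query access to a uniformly random string can be simulated without the string in $\widetilde O(q)$ time, with the same output distribution.*

The second statement uses the hash functions of [CPT15]. We cut off every subroutine at its stated time bound, so a failure affects only the error probability.

### 3.1 Sampling from a Score Oracle

A *score oracle* is a data structure that, given an edge $e$ and its weight, deterministically returns a number $\sigma_e>0$ in $\widetilde O(1)$ time. We store it in QRAM, so that it can be queried in superposition.

**Sampling Algorithm.** The *slots* of bucket $b$ are the pairs in $V\times\{1,\dots,2^{b+1}\}$. Slot $(v,i)$ *holds* the edge $e$ if $v$ is in bucket $b$, $e$ is the $i$-th edge of $v$, and $v$ owns $e$. This can be checked with $O(1)$ queries, and each edge of $E_b$ is held by exactly one slot. The following procedure takes rates $\lambda_e\in[0,\Lambda]$, for $e\in E_b$, that can be computed in $\widetilde O(1)$ time each.

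> **Draw$(b,\Lambda,\lambda)$**
> - Draw $J\sim\operatorname{Poi}(\Lambda n2^{b+1})$.
> - A random string defines $J$ independent *trials*. Each consists of a uniform slot and a uniform number $\xi\in[0,1]$.
> - A trial is a *success for $e$* if its slot holds $e$ and $\xi<\lambda_e/\Lambda$.
> - List the successful trials using Fact 3.3. Let $N_e$ be the number of successes for $e$, and return the nonzero values $N_e$.

By Poisson splitting, the $N_e$ are independent with $N_e\sim\operatorname{Poi}(\lambda_e)$. The trials are never written down; only the successes are.

**Lemma 3.4.** *Suppose that a score oracle satisfies $\sigma_e\le12\tau_e$ for all edges, and let $1\le s\le\operatorname{poly}(n)$. We can sample independent variables $N_e\sim\operatorname{Poi}(s\sigma_e)$ for all $e\in E$, within total variation distance $n^{-c}$, in $\widetilde O(sn\sqrt W)$ time. With high probability, $\sum_eN_e=O(sn)$.*

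*Proof.* Call $e\in E_b$ *light* if $\sigma_e\le144W/2^b$, and *heavy* otherwise. For each bucket we call Draw twice, once for each kind. The edges of the chosen kind get rate $s\sigma_e$, and the others get rate $0$.

- For light edges, take $\Lambda=144sW/2^b$. The expected number of trials is $288snW$. The expected number of successes is at most $s\sum_e\sigma_e\le12sn$.
- For heavy edges, take $\Lambda=12s$, which is allowed because $\tau_e\le1$. The expected number of trials is $24sn2^b$. Every heavy edge has $\tau_e>12W/2^b$, so by Corollary 2.3 the expected number of successes is at most $96snW/2^b$.

All four bounds are at least $1$, and with high probability the actual counts exceed them by at most a factor of $O(\log n)$. In both cases the product of the two bounds is $O(s^2n^2W)$. By Fact 3.3, each of the $2B$ calls takes $\widetilde O(sn\sqrt W)$ time. The last claim holds because $\sum_eN_e$ is Poisson with mean at most $12sn$. ∎

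### 3.2 Constructing the Score Oracle

Let $\gamma_i=2nW/2^i$, and let $t=O(\log n)$ be the first index with $\gamma_t\le1/n^2$. Write $K_i=L+\gamma_iI$. The eigenvalues of $L$ are at most $\gamma_0$, and its nonzero eigenvalues are at least $1/n^2$. (A unit vector that sums to zero on a component has two entries differing by at least $1/\sqrt n$, and they are joined by a path of fewer than $n$ edges.) Each edge vector $\chi_e$ lies in the range of $L$, so
$$R_e(K_i)\le R_e(L)\ \text{ for all }i,\qquad\text{and}\qquad R_e(K_t)\ge R_e(L)/2. \tag{1}$$

**Preprocessing Algorithm.** Below, $s=C\log n$ for a sufficiently large constant $C$.

> **Score Oracle Preprocessing**
> - Let $H_0$ be the empty graph on $V$.
> - For $i=0,1,\dots,t$:
>   - Build the sketch $\rho$ of Fact 3.1 for $M_i=L_{H_i}+\gamma_iI$, and define $\sigma_e=3w_e\rho_e$.
>   - If $i=t$, return the score oracle $\sigma$.
>   - Otherwise, sample $N_e\sim\operatorname{Poi}(s\sigma_e)$ using Lemma 3.4. Let $H_{i+1}$ have weights $w_eN_e/(s\sigma_e)$.

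**Lemma 3.5.** *The algorithm runs in $\widetilde O(n\sqrt W)$ time. With high probability, its output satisfies $\tau_e\le\sigma_e\le12\tau_e$ for all edges.*

*Proof.* We show by induction that, with high probability,
$$\tfrac12K_i\preceq M_i\preceq\tfrac32K_i .$$
This holds for $i=0$ because $L\preceq\gamma_0I$.

Suppose it holds for some $i<t$. Since $K_{i+1}\preceq K_i\preceq2K_{i+1}$, we have $\frac12K_{i+1}\preceq M_i\preceq3K_{i+1}$. By Fact 3.1 and (1), the scores of round $i$ satisfy
$$w_eR_e(K_{i+1})\ \le\ \sigma_e\ \le\ 12w_eR_e(K_{i+1})\ \le\ 12\tau_e .$$
The upper bound lets us apply Lemma 3.4, so the round takes $\widetilde O(n\sqrt W)$ time and $H_{i+1}$ has $\widetilde O(n)$ edges. The lower bound lets us apply Fact 3.2 with $x=w$, $K=K_{i+1}$, and error $1/2$. This gives the invariant for $i+1$.

In round $t$, the invariant and (1) give $R_e(L)/3\le R_e(M_t)\le2R_e(L)$. Hence $\tau_e\le\sigma_e\le12\tau_e$. ∎

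*Proof of the upper bound in Theorem 1.1.* Build the oracle of Lemma 3.5. Apply Lemma 3.4 with $s=C\varepsilon^{-2}\log n$, and output the weights $w_eN_e/(s\sigma_e)$. This takes $\widetilde O(n\sqrt W\varepsilon^{-2})$ time and produces $O(\varepsilon^{-2}n\log n)$ edges. Fact 3.2 with $K=L$ gives the spectral guarantee. ∎

## 4 Random Spanning Trees

We now use the score oracle to run a Markov chain on spanning trees. We need the following facts about a connected weighted multigraph $F$.

**Fact 4.1.**

1. *(Kirchhoff; see [LP16].) A tree drawn from $\mu_F$ contains an edge with probability equal to the leverage of that edge.*
2. *([FM92]; see [LP16, Chapter 4].) Add an edge $f$ to $F$. One can couple $T\sim\mu_F$ with a tree $T^+\sim\mu_{F+f}$ conditioned on $f\in T^+$, so that $T^+\setminus\{f\}\subseteq T$.*
3. *([ALOVV21].) If $F$ has $h$ edges, one can sample from $\mu_F$ within total variation distance $\delta$ in $O(h\log h\log(h/\delta))$ classical time.*

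Let $\sigma$ be the oracle of Lemma 3.5, and assume that its guarantee holds. Set $\lambda_e=s\sigma_e$, where $s=C\log n\ge16$.

> **One Step from a Spanning Tree $T$**
> - Sample independent $N_e\sim\operatorname{Poi}(\lambda_e)$ using Lemma 3.4.
> - Form a multigraph $F$ with $Z_e=N_e+\mathbf 1[e\in T]$ copies of each edge $e$. Each copy has weight $w_e/\lambda_e$.
> - Sample a tree from $\mu_F$, and move to the corresponding tree of $G$.

We first analyze this chain with exact sampling.

**Lemma 4.2.** *The distribution $\mu_G$ is stationary.*

*Proof.* Suppose $T\sim\mu_G$. For every integer $z\ge0$ we have $\Pr[N_e=z-1]=\Pr[N_e=z]\cdot z/\lambda_e$. So the probability of a pair $(T,Z)$ is proportional to
$$\prod_{e\in E}\Pr[N_e=Z_e]\cdot\prod_{e\in T}\frac{w_eZ_e}{\lambda_e},$$
where $Z$ is regarded as a fixed vector. The first product does not depend on $T$. Hence the last operation of the step resamples $T$ from its conditional distribution given $Z$. ∎

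Chains of this kind were analyzed in [ALV22] using entropic independence. Because we oversample by a logarithmic factor, a short coupling argument suffices.

**Lemma 4.3.** *After $r$ steps from any starting tree, the chain is within total variation distance $n2^{-r}$ of $\mu_G$.*

*Proof.* Let $\operatorname{dist}(T,T')=|T\setminus T'|$. This is the shortest-path metric for single edge exchanges, and it is always less than $n$. By path coupling [BD97], it suffices to couple one step from two trees at distance $1$ so that their expected distance becomes at most $1/2$.

Let $T'=T-e+f$. Use the same variables $N$ for both trees, obtaining multigraphs $F$ and $F'$. Let $F^+=F+f=F'+e$, where each added edge is one more copy.

Let $p$ be the leverage in $F^+$ of the added copy of $f$. A tree from $\mu_{F^+}$ avoids this copy with probability $1-p$, and conditioned on avoiding it, has distribution $\mu_F$. By Fact 4.1(2), we can therefore couple $\mu_F$ and $\mu_{F^+}$ with expected distance at most $p$.

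By Fact 3.2, with probability at least $7/8$ the copies counted by $N$ alone have Laplacian at least $L/2$. In that case
$$p\le\frac{w_f}{\lambda_f}\cdot2R_f(L)=\frac{2\tau_f}{s\sigma_f}\le\frac18 .$$
In all cases $p\le1$, so $\mathbb E[p]\le1/4$. The same argument couples $\mu_{F^+}$ and $\mu_{F'}$. Composing the two couplings gives expected distance at most $1/2$, and passing from copies to edges of $G$ does not increase distances. ∎

*Proof of the upper bound in Theorem 1.3.* Build the score oracle and a $1/2$-sparsifier of $G$. Start from any spanning tree of the sparsifier, and take $O(\log n)$ steps. In each step, Lemma 3.4 takes $\widetilde O(n\sqrt W)$ time. The multigraph $F$ has $\widetilde O(n)$ edges, so Fact 4.1(3) takes $\widetilde O(n)$ time. The mixing error and the errors of all subroutines sum to at most $n^{-c}$ for a suitable choice of constants. ∎

## 5 Lower Bounds

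Both lower bounds hide perfect matchings in a fixed bipartite graph. Let $D=\max\{2,\lfloor W\rfloor\}$ and $g=\lfloor n/(2D)\rfloor$, and let $1\le k\le g$. Take disjoint groups of nodes $A_i$ and $A_i'$ for $i\in\mathbb Z_g$, each of size $D$. The *blocks* are the sets of pairs $A_i\times A'_{i+j}$ for $i\in\mathbb Z_g$ and $0\le j<k$.

An input $z$ chooses a perfect matching in every block. We view $z$ as a binary string with $S=gkD\ge nk/4$ ones among $SD$ positions.

**Claim 5.1.** *Recovering $z$ with probability $0.6$ requires $\Omega(S\sqrt D)$ quantum queries to its bits.*

*Proof.* Recovering $z$ determines the product of the signs of its matchings. Relate two inputs if they differ by one transposition in one block. Related inputs have opposite signs, and each input is related to $S(D-1)/2$ others.

Consider a position where two related inputs differ. The input with a $1$ there has $D-1$ relatives that differ from it in that position. The input with a $0$ has exactly one. Ambainis's adversary theorem [Amb02] gives the bound
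$$\Omega\!\left(\sqrt{\frac{(S(D-1)/2)^2}{(D-1)\cdot1}}\right)=\Omega(S\sqrt D). \qquad ∎$$

Let $G_z$ give weight $h$ to the matched pairs and weight $\ell$ to the other pairs in blocks. If $W\ge2$, we take $(h,\ell)=(W,1)$. If $W<2$, we take $(h,\ell)=(1,0)$, so that $G_z$ is unweighted.

A query to $G_z$ can be simulated with $O(1)$ queries to $z$. In the first case the neighbor lists are fixed. In the second case we list neighbors by block, and $D=2$. In both cases $\ell\le h/2$, and every weighted degree is at most $2kh$.

### 5.1 Spectral Sparsifiers

*Proof of the lower bound in Theorem 1.1.* Let $k=\lfloor a\varepsilon^{-2}\rfloor$ for a small constant $a\le1/4$, and let $\varepsilon_0=\sqrt a$. Then $k\ge1$, and $W\varepsilon^{-2}\le n$ implies $k\le g$. Nodes outside the groups are left isolated.

Suppose an algorithm outputs an $\varepsilon$-sparsifier $H$ of $G_z$. Then $\|L_H-L\|\le\varepsilon\|L\|\le4\varepsilon kh$, so
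$$\|L_H-L\|_F^2\le16n\varepsilon^2k^2h^2 .$$
Guess each bit of $z$ by rounding the weight of its pair in $H$ to the nearer of $h$ and $\ell$. Each wrong guess corresponds to an entry of $L_H-L$ of magnitude at least $h/4$. So the number of wrong guesses is at most $256n\varepsilon^2k^2\le1024aS$.

Now correct the guesses by repeated Grover search. When $j$ errors remain, finding one takes $O(\sqrt{SD/j})$ expected queries [BBHT98]. Summing over $j$ and applying Markov's inequality, $O(\sqrt a\,S\sqrt D)$ queries find all errors with probability $0.99$.

We have now recovered $z$ with probability at least $0.66$. For small enough $a$, the corrections cost at most half of the bound in Claim 5.1. The sparsification algorithm must therefore make $\Omega(S\sqrt D)=\Omega(n\sqrt W\varepsilon^{-2})$ queries. ∎

### 5.2 Random Spanning Trees

*Proof of the lower bound in Theorem 1.3.* Writing the tree takes $\Omega(n)$ time, so we may assume that $\sqrt W$ is at least a large constant times $\log n$. Take $k=2$, and attach the nodes outside the groups as a pendant path of unit edges. The resulting graph is connected and has weighted degrees at most $4W$.

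The effective resistance of an edge is at least the reciprocal of the weighted degree of either endpoint. So every matched pair has leverage at least $1/4$, and it appears in the sampler's output with probability at least $1/8$. With high probability, $O(\log n)$ independent runs reveal every matched pair. We then recover $z$ by querying the $O(n\log n)$ pairs that appeared.

If one run makes $q$ queries, Claim 5.1 gives $(q+n)\log n=\Omega(n\sqrt W)$. Hence $q=\Omega(n\sqrt W/\log n)$. ∎

## 6 Constructing Adjacency Oracles for Spectral Sparsifiers

In this section $G$ is unweighted and all algorithms are classical. We can no longer find the heavy edges. Instead we sample by degree alone, and we reduce the weight of any sampled edge that looks heavy. To show that little is lost, we first prove that all edges can be made light by reweighting only $n$ of them.

For $e\in E_b$, write $\kappa_e=2^{-b}$, and let $\beta=8B+20$. The numbers $\gamma_i$ and matrices $K_i$ are as in Section 3.2.

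**Lemma 6.1.** *There is $x\in(0,1]^E$ such that $x_eR_e(L_x+\gamma_tI)\le\beta\kappa_e$ for every edge, and $x_e=1$ for all but at most $n$ edges.*

Reweighting to cap leverages is due to Cohen et al. [CLMMPS15]. What we add is the bound of $n$ on the number of changed edges, which comes from Lemma 2.2.

*Proof.* Maximize
$$\sum_e\beta\kappa_e\ln x_e-\ln\det(L_x+\gamma_tI)$$
over $(0,1]^E$. The determinant is at least $\gamma_t^n$, so the objective tends to $-\infty$ as any $x_e\to0$, and a maximizer exists. At the maximizer, the partial derivatives give $x_eR_e(L_x+\gamma_tI)\le\beta\kappa_e$, with equality on the set $Z=\{e:x_e<1\}$.

Let $X$ be the set of nodes that have more than half of their edges in $Z$. Then $\sum_{v\in X}d_v\le4|Z|$. For a bucket $b$, apply Lemma 2.2 with $d=2^{b-1}$ and the sets
$$U=\{v\notin X:d_v\ge2^b\},\qquad X_b=\{v\in X:d_v\ge2^b\}.$$
Each edge of $Z\cap E_b$ contributes at least $(\beta-12)/2^b$ to the sum in that lemma. Therefore
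$$(\beta-12)\,|Z\cap E_b|\le8n+2^b|X_b| .$$
Now sum over $b$, using $\sum_b2^b|X_b|\le2\sum_{v\in X}d_v\le8|Z|$. We get $(\beta-20)|Z|\le8nB$, that is, $|Z|\le n$. ∎

The vector $x$ is used only in the analysis.

**Preprocessing Algorithm.** Let $s=C\log n$ and $\lambda_e=12s\beta\kappa_e$.

> **Sparsifier Adjacency Oracle Preprocessing**
> - Let $H_0$ be the empty graph on $V$.
> - For $i=0,1,\dots,t$:
>   - Build the sketch $\rho$ for $M_i=L_{H_i}+\gamma_iI$, and define $\sigma_e=3\rho_e$.
>   - If $i=t$, return the score oracle $\sigma$.
>   - Otherwise, sample independent $N_e\sim\operatorname{Poi}(\lambda_e)$. Let $H_{i+1}$ have weights $x'_eN_e/\lambda_e$, where $x'_e=\min\{1,\,12\beta\kappa_e/\sigma_e\}$.

To sample the $N_e$, we run Draw with $\Lambda=12s\beta/2^b$ in each bucket and inspect all of its trials directly. There are $\widetilde O(n)$ trials with high probability, so preprocessing takes $\widetilde O(n)$ time.

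**Lemma 6.2.** *With high probability, the output satisfies $\sigma_e\ge\tau_e$ for all edges, and $\sum_e\min\{1,\sigma_e\}\le13n$.*

*Proof.* We maintain the invariant
$$\tfrac12(L_x+\gamma_iI)\preceq M_i\preceq\tfrac32K_i ,$$
which holds for $i=0$. If it holds in round $i$, then its left side gives
$$\sigma_e\le12R_e(L_x+\gamma_tI)\le12\beta\kappa_e/x_e, \tag{2}$$
so $x'_e\ge x_e$. For $i<t$, its right side gives $\sigma_e\ge R_e(K_{i+1})$, as in Lemma 3.5. We apply Fact 3.2 twice to the same variables $N_e$, with error $1/2$.

- Take the weights $x'$ and the matrix $K_{i+1}$. This is allowed because $s\,x'_eR_e(K_{i+1})\le s\,x'_e\sigma_e\le\lambda_e$. Since $L_{x'}\preceq L$, we obtain $M_{i+1}\preceq\frac32K_{i+1}$.
- Take the weights $x$ and the matrix $L_x+\gamma_{i+1}I$. This is allowed by Lemma 6.1. Since $x'\ge x$, we obtain $M_{i+1}\succeq\frac12(L_x+\gamma_{i+1}I)$.

In round $t$, the invariant and (1) give $\sigma_e\ge2R_e(K_t)\ge\tau_e$. By (2), the edges with $x_e=1$ have total score at most $12\sum_ex_eR_e(L_x+\gamma_tI)\le12n$. The remaining edges contribute at most $n$ to $\sum_e\min\{1,\sigma_e\}$. ∎

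**Query Algorithm.** Let $r=\Theta(\log n)$ be a sufficiently large even integer, and let $s'=Cr\varepsilon^{-2}$. During preprocessing we also store an $r$-wise independent hash function $\xi$ from pairs of nodes to $[0,1]$.

> **Sparsifier Adjacency Oracle Query**
> - Given an edge $e$, compute $p_e=\min\{1,s'\sigma_e\}$.
> - If $\xi(e)<p_e$, return the weight $1/p_e$. Otherwise, return $0$.

*Proof of Theorem 1.4.* A query takes $\widetilde O(1)$ time. Limited independence suffices by the moment argument of [DMVZ20], which we recall. Let $H$ be the graph defined by the answers, and let $\Delta=(L^+)^{1/2}(L_H-L)(L^+)^{1/2}$.

First suppose that the hash values are fully independent. Since $\sigma_e\ge\tau_e$, the matrix Bernstein inequality gives, for all $u>0$,
$$\Pr[\|\Delta\|\ge u]\le2n\exp\!\left(-\frac{s'u^2}{2+2u/3}\right).$$
Integrating this bound yields $\mathbb E\operatorname{tr}\Delta^r\le2n^2(\varepsilon/2)^r$ when $C$ is large enough. Also, $|E(H)|$ is a sum of independent indicators with mean at most $13s'n$, so $\mathbb E|E(H)|^r\le(13s'n+r)^r$.

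Both expectations involve only polynomials of degree $r$ in the edge indicators, so they are the same under $r$-wise independence. By Markov's inequality, except with probability $(2n^2+1)2^{-r}$, we have $\|\Delta\|\le\varepsilon$ and $|E(H)|=O(\varepsilon^{-2}n\log n)$. ∎
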